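\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\Wb}{\mathbf{W}}
\newcommand{\Bb}{\mathbf{B}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\operatorname{Sym}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}

\begin{document}

\title[Coalescent actions of positive entropy]
{A sofic group has a coalescent action of positive entropy exactly when it is not amenable}
\author{Claude}
\date{Autonomous unpublished manuscript}

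\begin{abstract}
A measure preserving system is coalescent if all of its endomorphisms are invertible. Austin, Glasner, Thouvenot and Weiss proved that a free ergodic positive entropy action of an infinite amenable group is never coalescent. We show that every nonamenable sofic group has a free mixing action of positive entropy whose only endomorphisms are the central elements of the group. Every countable nonamenable group, sofic or not, has a free mixing action with a Bernoulli factor and no endomorphisms other than these.
\end{abstract}

\keywords{coalescence, centralizer, sofic entropy, amenability, expander codes}
\subjclass[2020]{37A35, 37A15, 37A20}

\maketitle
\tableofcontents

\section*{Introduction}

Let $G$ be a countably infinite group and let $\Xb=(X,\mu)$ be a $G$-system, that is, a measure preserving action of $G$ on a standard probability space. An {\em endomorphism} of $\Xb$ is a factor map from $\Xb$ to itself, and $\Xb$ is {\em coalescent} if every endomorphism is invertible. The invertible endomorphisms form the {\em centralizer} of $\Xb$. Each element $\gamma$ of the center $Z(G)$ gives an endomorphism $x\mapsto\gamma x$, and we call these endomorphisms {\em trivial}. Maps that agree almost everywhere are identified.

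Parry asked whether a transformation of positive entropy can be coalescent (see \cite{N}). Austin, Glasner, Thouvenot and Weiss \cite{AGTW} showed that an ergodic one cannot. They proved that for amenable $G$ every free ergodic system of positive entropy is {\em dominant}, meaning that it is isomorphic to its generic infinite-to-one extension. Zero entropy systems are never dominant \cite{AGTW,Lo}, and they can be as rigid as one likes: Ornstein \cite{O} built a mixing transformation commuting only with its powers, and Rudolph \cite{Ru} one with minimal self-joinings.

For nonamenable groups there are good reasons to expect positive entropy to produce even more endomorphisms. Seward \cite{Se} extended Sinai's theorem to all countable groups, so that a free ergodic system of positive entropy always has a nontrivial Bernoulli factor. Moreover, by Bowen's extension \cite{Bo2} of an example of Ornstein and Weiss \cite{O-W}, a nontrivial Bernoulli shift over a nonamenable group factors onto every other one. Our main result is that nevertheless the complete rigidity known from zero entropy occurs in positive entropy, over every nonamenable sofic group.

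\begin{thm}\label{main}
Let $G$ be a countable nonamenable group. There is a free mixing $G$-system $\Xb$, with a finite generator and a nontrivial Bernoulli factor, such that:
\begin{enumerate}
\item every endomorphism of $\Xb$ is trivial;
\item more generally, every factor map from the Cartesian power $\Xb^{\N}$ to $\Xb$ is a coordinate projection followed by a trivial endomorphism.
\end{enumerate}
If $G$ is sofic then $\Xb$ can be chosen to have positive, and indeed arbitrarily large, entropy with respect to some sofic approximation, and hence also positive Rokhlin entropy.
\end{thm}

Thus the answer to Parry's question characterizes amenability.

\begin{cor}\label{char}
For a countably infinite group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ is amenable.
\item No ergodic $G$-system with a nontrivial Bernoulli factor is coalescent.
\end{enumerate}
If $G$ is sofic they are also equivalent to each of the following, where positive entropy means positive entropy for some sofic approximation.
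\begin{enumerate}
\setcounter{enumi}{2}
\item No free ergodic $G$-system of positive entropy is coalescent.
\item Every free ergodic $G$-system of positive entropy has an uncountable centralizer.
\end{enumerate}
\end{cor}

\begin{proof}
If $G$ is not amenable, Theorem \ref{main} shows that (2), (3) and (4) fail. Let $G$ be amenable. Then sofic entropy is classical entropy (see \cite{K-L}), and a system with a nontrivial Bernoulli factor is free and has positive entropy. So (2) and (3) follow from the dominance theorem of \cite[Section 4]{AGTW}. By Austin's weak Pinsker theorem \cite{Au} a system as in (4) has a nontrivial Bernoulli direct factor. By \cite{O-W} this factor is isomorphic to an infinite product $\prod_n(\Bb_n\times\Bb_n)$ of nontrivial Bernoulli shifts. Exchanging the two copies of $\Bb_n$ for any set of indices $n$ gives (4).
\end{proof}

The closest earlier results concern the weak Pinsker property. Bowen \cite{Bo3} showed that it fails for free groups of large rank. Austin, Bowen and Shriver \cite{ABS} then used low density parity check codes to find, over certain free products of finite cyclic groups, systems of completely positive entropy with no Bernoulli direct factor. A system with a nontrivial Bernoulli direct factor is never coalescent, so the systems of Theorem \ref{main} have no such factor either. We know of no earlier example, over any infinite group, of a free ergodic system of positive entropy that is coalescent or has only trivial automorphisms.

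The idea of using codes comes from \cite{ABS}. In Section \ref{sec-gap} we attach to any nonamenable group a subshift $\Omega$ modelled on the expander codes of Tanner \cite{Ta} and of Sipser and Spielman \cite{S-S}. Its minimum distance forces distinct equivariant maps into $\Omega$ to be far apart. In Section \ref{sec-base} we find a suitable system $\Yb$ on $\Omega$, which then has only countably many endomorphisms. In Section \ref{sec-rel} we build a hyperfinite subrelation of its orbit relation that is in general position with respect to all of them. The system $\Xb$, studied in Section \ref{sec-end}, is obtained from $\Yb$ by labelling the classes of this subrelation independently. Soficity is used only to estimate entropy.

\section{A gap for maps into expander codes}\label{sec-gap}

From now on $G$ is a countable nonamenable group. For a compact metric space $A$ it acts on $A^G$ by $(gx)(h)=x(hg)$. We write $\F$ for the field with two elements and put $\delta=1/100$.

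For all large $m$ there is a subspace $C\subset\F^m$ of codimension at most $m/5$ such that
\begin{equation}\label{code}
\text{every nonzero vector of $C\cup C^\perp$ has at least $\delta m$ nonzero entries.}
\end{equation}
To see this let $C^\perp$ be spanned by $\lfloor m/5\rfloor$ independent uniform vectors. A given nonzero vector lies in $C\cup C^\perp$ with probability at most $2^{-\lfloor m/5\rfloor}+2^{-4m/5}$, while at most $2^{m/10}$ vectors have fewer than $\delta m$ nonzero entries.

Let $\lambda$ be the left regular representation of $G$. By Kesten's theorem \cite{Ke} the average of $\lambda$ over some finite subset of $G$ has norm less than $1$. Taking a high power of this operator we obtain a list $s_1,\dots,s_m\in G$, with repetitions allowed, such that
\begin{equation}\label{kesten}
\Big\|\frac1m\sum_{i=1}^m\lambda(s_i)\Big\|\le\frac\delta2 .
\end{equation}
Here $m$ can be as large as we wish. We fix $m>2/\delta$, the list $(s_i)$ and the subspace $C$, and define the closed invariant subgroup
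$$
\Omega=\big\{x\in(\F^m)^G:\ x(h)\in C\ \text{ and }\ (x_i(s_ih))_{i=1}^m\in C\ \text{ for all }h\in G\big\}.
$$

\begin{defn}
A $G$-system is {\em expanding} if $\|\frac1m\sum_i f\circ s_i\|_2\le\frac\delta2\|f\|_2$ for every $f\in L^2$ of mean zero. It has {\em regular spectrum} if its Koopman representation on the functions of mean zero embeds in a multiple of $\lambda$.
\end{defn}

A system with regular spectrum is mixing, and by (\ref{kesten}) it is expanding. Bernoulli shifts have regular spectrum, and so does a countable product of systems with regular spectrum. A factor of an expanding system is expanding. Since the defining inequality need only be tested on continuous functions minus their means, a weak limit of expanding invariant measures on $A^G$ is also expanding.

The next lemma is the usual minimum distance estimate for expander codes, with a $G$-system in place of a finite graph. The maps in it are not required to preserve any given measure.

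\begin{lem}\label{gap}
Let $(W,\kappa)$ be an expanding system and let $\Phi,\Phi':W\to\Omega$ be measurable and equivariant. Then either $\Phi=\Phi'$ a.e., or
$$
\kappa\{w:\Phi(w)(e)\ne\Phi'(w)(e)\}\ge\delta^2/2 .
$$
In particular there are only countably many measurable equivariant maps $W\to\Omega$.
\end{lem}

\begin{proof}
Put $\phi(w)=\Phi(w)(e)-\Phi'(w)(e)$ and $\phi^*(w)=(\phi_i(s_iw))_{i=1}^m$. The configuration $(\phi(hw))_{h\in G}=\Phi(w)-\Phi'(w)$ lies in $\Omega$, so both $\phi$ and $\phi^*$ take values in $C$. Let
$$
P=\{\phi\neq0\},\qquad P^*=\{\phi^*\ne0\},\qquad \alpha=\frac1m\sum_i\kappa\{\phi_i=1\}=\frac1m\sum_i\kappa\{\phi^*_i=1\}.
$$
By (\ref{code}) both $\kappa(P)$ and $\kappa(P^*)$ are at most $\alpha/\delta$. If $\phi_i^*(w)=1$ then $w\in P^*$ and $s_iw\in P$. Hence
\begin{align*}
\alpha\le\Big\langle 1_{P^*},\frac1m\sum_i1_P\circ s_i\Big\rangle
&\le\kappa(P)\kappa(P^*)+\frac\delta2\sqrt{\kappa(P)\kappa(P^*)}\\
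&\le\frac{\alpha^2}{\delta^2}+\frac\alpha2 .
\end{align*}
So either $\alpha=0$, and then $\Phi=\Phi'$, or $\kappa(P)\ge\alpha\ge\delta^2/2$. The last assertion follows because the measurable functions $W\to\F^m$ form a separable space under convergence in measure.
\end{proof}

\section{A positive entropy system on the code}\label{sec-base}

Let $M$ be the countable space of linear forms
$$
\xi(x)=\sum_{h\in G}\sum_{i=1}^m\xi_i(h)x_i(h),\qquad x\in(\F^m)^G,
$$
with finitely many nonzero coefficients, and put $\xi^g(x)=\xi(gx)$. A {\em submodule} is a subspace $N\subset M$ invariant under all the maps $\xi\mapsto\xi^g$. We write $\Yb_N$ for the action of $G$ on the common kernel of $N$, with its Haar measure. The dual group of this kernel is $M/N$. Suppose that
\begin{equation}\label{stab}
\xi+\xi^g\in N\ \text{ for infinitely many }g\quad\Longrightarrow\quad\xi\in N .
\end{equation}
Then $G$ permutes the nontrivial characters with finite stabilizers, and so $\Yb_N$ has regular spectrum.

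The group $\Omega$ is the common kernel of the submodule $N_\Omega$ that consists of the forms $\xi_{a,b}$ with coefficients
$$
(\xi_{a,b})_i(h)=a_i(h)+b_i(s_i^{-1}h),
$$
where $a,b:G\to C^\perp$ are finitely supported.

\begin{prop}\label{base1}
The system $\Yb_{N_\Omega}$ is free, has regular spectrum, and has a nontrivial Bernoulli factor.
\end{prop}

\begin{proof}
Form a bipartite graph on two copies of $G$, with an edge $(h,i)$ joining the left vertex $h$ to the right vertex $s_i^{-1}h$. The support of a form is then a set of edges. Regard $A=\supp a$ as a set of left vertices and $B=\supp b$ as a set of right vertices. By (\ref{kesten}) the number of edges between $A$ and $B$ is at most $\frac{\delta m}2\sqrt{|A||B|}\le\frac{\delta m}4(|A|+|B|)$. Only on these edges can $a$ and $b$ cancel, so (\ref{code}) gives
\begin{equation}\label{weight}
|\supp\xi_{a,b}|\ge\frac{\delta m}2(|A|+|B|),\qquad\text{where }\ \frac{\delta m}{2}>1 .
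\end{equation}

If $\xi_{a,b}$ is supported on edges of the form $(h,1)$ then $|\supp\xi_{a,b}|\le|A|+|B|$, and so $\xi_{a,b}=0$. Therefore the variables $x_1(h)$, $h\in G$, are independent and uniform. This is a nontrivial Bernoulli factor, and freeness follows.

It remains to check (\ref{stab}). Let $\xi\ne0$ and $r=2|\supp\xi|$. For all but finitely many $g$, no connected set of at most $r$ vertices is incident to both $\supp\xi$ and $\supp\xi^g$. Suppose that $\xi+\xi^g=\xi_{a,b}$ for such a $g$. By (\ref{weight}) we have $|A|+|B|\le r$. Let $a',b'$ be the restrictions of $a,b$ to those connected components of $A\sqcup B$ that are incident to $\supp\xi$. These components are not incident to $\supp \xi^g$, and no edge is incident to two components. Hence $\xi=\xi_{a',b'}\in N_\Omega$.
\end{proof}

For sofic $G$ we will pass to a subgroup of $\Omega$, since we do not know that the Haar measure of $\Omega$ has finite models. We first recall the definition of sofic entropy \cite{Bo1}, in the form used in \cite[Section 2]{ABS}.

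Given finite sets $V_n$, ``most $v$'' will mean all but $o(|V_n|)$ of the points $v\in V_n$. A {\em sofic approximation} $\Sigma$ is a sequence of maps $\sigma_n:G\to\Sym(V_n)$ such that for all $g,h\in G$ we have $\sigma_n(gh)v=\sigma_n(g)\sigma_n(h)v$ for most $v$, and for all $g\ne e$ we have $\sigma_n(g)v\ne v$ for most $v$. For a finite set $A$ and $x\in A^{V_n}$ define $x^v\in A^G$ by $x^v(h)=x(\sigma_n(h)v)$, and let $P_x$ be the distribution of $x^v$ for a uniformly chosen $v$. The entropy of an invariant measure $\mu$ on $A^G$ is
$$
h_\Sigma(\mu)=\inf_{\Ocal}\limsup_{n\to\infty}\frac1{|V_n|}\log\big|\{x\in A^{V_n}:P_x\in\Ocal\}\big|,
$$
where $\Ocal$ runs over the weakly open neighborhoods of $\mu$. It is an isomorphism invariant, and it is bounded above by the Rokhlin entropy, which is the infimum of the entropies of the generating partitions.

Counting solutions of linear equations in finite models is familiar from the work of Gaboriau and Seward \cite{G-S}. Our passage to an extremal subgroup is in the spirit of Hayes' max-min principle \cite{Ha}.

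\begin{prop}\label{base2}
If $G$ is sofic, there are a submodule $N\supset N_\Omega$ and a sofic approximation $\Sigma$ such that $\Yb_N$ is free, has regular spectrum, has a nontrivial Bernoulli factor, and satisfies $h_\Sigma(\Yb_N)\ge\frac{3m}5\log2$.
\end{prop}

\begin{proof}
Given a sofic approximation and $\xi\in M$, let $\xi_v$ be the linear form $x\mapsto\xi(x^v)$ on $(\F^m)^{V_n}$. For each $g$ we have $(\xi^g)_v=\xi_{\sigma_n(g)v}$ for most $v$. So for any sequence $L=(L_n)$ of subspaces $L_n\subset(\F^m)^{V_n}$ the set
$$
N(L)=\{\xi\in M:\ \xi_v\text{ vanishes on }L_n\text{ for most }v\}
$$
is a submodule. Call $L$ a {\em witness} for a submodule $N$ if
$$
N\subset N(L)\qquad\text{and}\qquad\liminf_n\frac{\dim L_n}{|V_n|}\ge\frac{3m}5 .
$$
Call $N$ {\em admissible} if it has a witness over every sofic approximation.

The submodule $N_\Omega$ is admissible, because the conditions $x(v)\in C$ and $(x_i(\sigma_n(s_i)v))_i\in C$, for all $v \in V_n$, define a subspace of codimension at most $\frac{2m}5|V_n|$. The union of a chain of admissible submodules is also admissible. Indeed, enumerate the union, let $L^{j}$ be a witness for a member of the chain containing its first $j$ elements, and take $L_n=L_n^{j(n)}$ with $j(n)\to\infty$ slowly enough. By Zorn's lemma there is a maximal admissible submodule $N\supset N_\Omega$.

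\medskip

{\bf Part I}: $\Yb_N$ has regular spectrum and is free.

Suppose that $\xi+\xi^g\in N$ for infinitely many $g$, and let $L$ be any witness for $N$. Using $k$ such elements $g$, we see that for most $v$ the restriction of $\xi_v$ to $L_n$ equals that of $\xi_u$ for at least $k$ points $u$. So there are at most $|V_n|/k+o(|V_n|)$ different restrictions. As $k$ is arbitrary, the common kernel in $L_n$ of all the forms $\xi_v$ has codimension $o(|V_n|)$ in $L_n$. Thus the submodule generated by $N$ and $\xi$ is admissible, and $\xi\in N$ by maximality. This proves (\ref{stab}).

Suppose that some $g\ne e$ acts trivially on $\Yb_N$. Then all the forms $x_i(g)+x_i(e)$ lie in $N$. For a witness $L$, the elements of $L_n$ are therefore constant on the components of a graph on $V_n$ in which most vertices are not isolated. This gives $\dim L_n\le(\frac m2+o(1))|V_n|$, a contradiction. So the action is faithful. By a theorem of Tucker-Drob \cite{TD}, in a nontrivial mixing action the stabilizers of almost all points equal one fixed finite normal subgroup. Hence $\Yb_N$ is free.

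\medskip

{\bf Part II}: the entropy estimate.

Let $\xi\notin N$. By maximality there is a witness $L$ for $N$, over some sofic approximation, with $\xi\notin N(L)$. After passing to a subsequence, the proportion of $v$ for which $\xi_v$ vanishes on $L_n$ is bounded away from $1$.

If $L$ and $L'$ are sequences of subspaces over $(\sigma_n)$ and $(\sigma_n')$, then the functions
$$
(v,v')\mapsto x(v)+x'(v'),\qquad x\in L_n,\ x'\in L'_n,
$$
form a sequence of subspaces $L''$ over the sofic approximation $(\sigma_n\times\sigma_n')$. A form $\xi_{(v,v')}$ vanishes on $L''_n$ exactly when $\xi_v$ vanishes on $L_n$ and $\xi_{v'}$ vanishes on $L'_n$. So the proportions of vanishing multiply.

Enumerate $M\setminus N$. Taking finite products, we find for each $j$ a sofic approximation and a sequence $L^j$ with $N\subset N(L^j)$, for which each of the first $j$ elements of $M\setminus N$ has proportion of vanishing at most $1/j$. Choosing one sufficiently late term for each $j$, we obtain a sofic approximation $\Sigma$ and a sequence $L$ such that
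\begin{equation}\label{exact}
\frac{|\{v:\xi_v\text{ vanishes on }L_n\}|}{|V_n|}\longrightarrow
\begin{cases}1&\text{if }\xi\in N,\\0&\text{if }\xi\notin N.\end{cases}
\end{equation}
Since $N$ is admissible it has a witness over this $\Sigma$, and adding that witness to $L$ preserves (\ref{exact}). So we may assume that $\liminf\dim L_n/|V_n|\ge3m/5$.

Let $x$ be uniformly distributed in $L_n$ and let $\nu$ be the Haar measure of $\Yb_N$. The left side of (\ref{exact}) equals $\E\int(-1)^\xi\,dP_x$, so $\E P_x\to\nu$. Every limit point of the distributions of the random measures $P_x$ is carried by invariant measures and has barycenter $\nu$. As $\nu$ is ergodic, $P_x\to\nu$ in probability. For each neighborhood $\Ocal$ of $\nu$ and all large $n$, at least half of the elements of $L_n$ therefore have $P_x\in\Ocal$. This gives $h_\Sigma(\nu)\ge\frac{3m}5\log2$.

Finally, a free ergodic system of positive Rokhlin entropy has a nontrivial Bernoulli factor, by Seward's theorem \cite{Se}.
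\end{proof}

\section{A hyperfinite subrelation in general position}\label{sec-rel}

Let $\Yb=(Y,\nu)$ be the system of Proposition \ref{base2} if $G$ is sofic, and that of Proposition \ref{base1} otherwise. We remove a null set so that $G$ acts freely on $Y\subset\Omega$. Let $\Wb=(W,\bar\nu)$ be the power $\Yb^\N$, with points $w=(w_1,w_2,\dots)$, and let $\Theta$ be the set of factor maps $\Wb\to\Yb$. The system $\Wb$ has regular spectrum, so $\Theta$ is countable by Lemma \ref{gap}.

\begin{prop}\label{rel}
There are Borel subrelations $S_0\subset S_1\subset\cdots$ of the orbit relation of $\Yb$, each with finite classes, and Borel maps $c_k:Y\to G$, with the following properties. Write $[y]$ for the class of $y$ under $S=\bigcup_kS_k$. Then
$$
[c_k(y)y]=[y]\qquad\text{and}\qquad c_k(c_k(y)y)=c_k(y)^{-1},
$$
so that for each $\theta\in\Theta$ the map $\tau_k^\theta(w)=c_k(\theta w)w$ is a measure preserving involution of $W$. Moreover:
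\begin{enumerate}
\item[(a)] $\nu\{y:[gy]=[y]\}\to0$ as $g\to\infty$.
\item[(b)] If $\theta\in\Theta$ and $f\in L^2(\bar\nu)$ is real with $\E(f\mid\theta)=0$, then $\langle f\circ\tau_k^\theta,f\rangle\to0$ as $k\to\infty$.
\item[(c)] If $\theta\in\Theta$, $j\in\N$ and $g,h\in G$, then
$$
\bar\nu\big\{w:\ [gw_j]=[h(\tau^\theta_kw)_j]\ \text{ and }\ [gw_j]\ne[\theta w]\big\}\to0\qquad\text{as }k\to\infty .
$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $F_1\subset F_2\subset\cdots$ be finite symmetric sets containing $e$ whose union is $G$. Write $\Theta=\{\theta_1,\theta_2,\dots\}$, and for each $l$ choose a sequence $(f_{l,i})_i$ that is dense among the real $f\in L^2(\bar\nu)$ with $\E(f\mid\theta_l)=0$.

\medskip

{\bf Part I}: the construction.

Let $S_0$ be equality. At stage $k$ we are given $S_{k-1}$ and a finite symmetric set $D\ni e$ such that $y\,S_{k-1}\,gy$ implies $g\in D$. We will join most of the classes of $S_{k-1}$ in pairs.

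Choose a Borel set $Q$ meeting each $S_{k-1}$-class exactly once, and let $r_k(y)\in Q$ be the representative of $y$. The {\em shape} of $q\in Q$ is the set $\{d\in D:dq\,S_{k-1}\,q\}$. Choose a finite partition $\Pcal$ of $Q$ such that:
\begin{enumerate}
\item[(P1)] the shape is constant on each cell, and each cell has measure at most $2^{-k}/|D|$;
\item[(P2)] for all $l,j\le k$ and $g\in F_k$, the set of $w$ for which $r_k(\theta_lw)$ and $r_k(gw_j)$ are distinct points of the same cell has measure at most $2^{-k}$.
\end{enumerate}
This is possible because $\nu$ has no atoms and $Q$ has a refining sequence of finite partitions that separates points.

Put $\eta=2^{-k}/(|D||\Pcal|)$. As long as the unmatched part of some cell $P \in \Pcal$ has measure greater than $\eta$, we divide that part into two sets $Q',Q''$ of equal measure, choose an element $a\in G$, and match each
$$
q\in E_a:=Q'\cap a^{-1}Q''
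$$
with $aq$. We call $a$ a {\em jump of stage $k$}, and write $P_a=P$ and $B_a=D\{a,a^{-1}\}D$. The jump is chosen so that:
\begin{enumerate}
\item[(J1)] $\nu(E_a)\ge\eta^2/5$;
\item[(J2)] the set $F_kB_aF_k$ does not contain $e$, and is disjoint from $B_{a'}$ for every jump $a'$ chosen before $a$, at this stage or an earlier one;
\item[(J3)] for all $d\in D$ and $l,i\le k$,
$$
\Big|\int_{\theta_l^{-1}E_a}f_{l,i}(dw)\,f_{l,i}(daw)\,d\bar\nu(w)\Big|\le\frac{2^{-k}\eta^2}{10|D|}.
$$
\end{enumerate}
Each condition excludes only finitely many $a$. This is clear for (J2), and for (J1) it holds because $\Yb$ is mixing and $\nu(Q')\nu(Q'')>\eta^2/4$. The integral in (J3) equals $\int f'(w)f''(aw)\,d\bar\nu(w)$, where
$$
f'(w)=1_{Q'}(\theta_lw)f_{l,i}(dw),\qquad f''(w)=1_{Q''}(\theta_lw)f_{l,i}(dw).
$$
These functions have mean zero because $\theta_l$ is equivariant and $\E(f_{l,i}\mid\theta_l)=0$. Since $\Wb$ is mixing, the integral tends to zero as $a\to\infty$.

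By (J1) the procedure stops after at most $5/\eta^2$ jumps. Let $S_k$ be obtained from $S_{k-1}$ by joining the classes of matched points. Matched points have the same shape. For $q\in E_a$ and $d$ in the shape of $q$ put
$$
c_k(dq)=dad^{-1},\qquad c_k(daq)=da^{-1}d^{-1}.
$$
On the remaining set $U_k=\{y:r_k(y)\text{ is unmatched}\}$ put $c_k=e$. Then $\nu(U_k)\le|D||\Pcal|\eta=2^{-k}$, and $c_k$ satisfies the two identities in the statement. The union of $D$ and the new sets $B_a$ serves as $D$ at the next stage.

\medskip

{\bf Part II}: the verification.

The point of (J2) is that a jump can be recognized after a bounded perturbation. Precisely, if $a$ is a jump of stage $k$, then
\begin{equation}\label{key}
[gy]=[y]\ \text{ and }\ g\in F_kB_aF_k\quad\Longrightarrow\quad r_k(y)\in P_a .
\end{equation}
Indeed $g\ne e$, so $y$ and $gy$ first become equivalent at some stage $k' \geq 1$, when their representatives are matched by a jump $a'$. Then $r_{k'}(y)\in P_{a'}$, and $g\in B_{a'}$ because the action is free. If $a'$ was chosen before $a$, this contradicts (J2) for $a$. If $a'$ was chosen after $a$, then $B_a$ meets $F_kB_{a'}F_k\subset F_{k'}B_{a'}F_{k'}$, which contradicts (J2) for $a'$. So $a'=a$ and $k'=k$, and (\ref{key}) follows.

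(a) If $g\ne e$ lies in no set $B_a$, then $[gy]\ne[y]$ for all $y$. If $g\in B_a$ for a jump of stage $k$, then (\ref{key}) and (P1) give $\nu\{y:[gy]=[y]\}\le|D|\,\nu(P_a)\le2^{-k}$. Each stage accounts for only finitely many $g$.

(b) For $\theta=\theta_l$ and $f=f_{l,i}$ with $l,i\le k$ we have
$$
\langle f\circ\tau_k^\theta,f\rangle=\int_{\theta^{-1}U_k}f^2\,d\bar\nu+2\sum_a\sum_d\int_{\theta^{-1}E_a}f(dw)f(daw)\,d\bar\nu(w),
$$
where $a$ runs over the jumps of stage $k$ and $d$ over the shape of $P_a$. The first term tends to zero, and by (J3) the second has absolute value at most $2^{-k}$. The general case follows by density.

(c) Let $\theta=\theta_l$, and let $k$ be so large that $l,j\le k$ and $g,h\in F_k$. Suppose that $w$ lies in the set in (c) and that $\theta w\notin U_k$. Then there is a jump $a$ of stage $k$ with $r_k(\theta w)\in P_a$ and $c:=c_k(\theta w)\in B_a$. Since $h(\tau_k^\theta w)_j=(hcg^{-1})gw_j$, we get $r_k(gw_j)\in P_a$ from (\ref{key}). The points $r_k(\theta w)$ and $r_k(gw_j)$ are distinct, because $[gw_j]\ne[\theta w]$. By (P2) the set in (c) therefore has measure at most $\nu(U_k)+2^{-k}\le2^{1-k}$.
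\end{proof}

\section{Every endomorphism is trivial}\label{sec-end}

Choose $y\in Y$ according to $\nu$. Give the $S$-classes in the orbit $Gy$ independent labels in $\{0,1\}$, each equal to $1$ with probability $1/3$, and let $z(h)$ be the label of $[hy]$. Let $\mu$ be the distribution of $(y,z)\in\Omega\times\{0,1\}^G$. It is invariant, since $(gz)(h)=z(hg)$ is the label of $[h(gy)]$. This defines our system $\Xb=(X,\mu)$, which has a finite generator. It is a relative version of a generalized Bernoulli shift; compare the work of Popa and Vaes \cite{P-V} on the symmetries of such shifts.

For $0\le t\le1$ let $z^t$ be obtained from $z$ by resampling the label of each class, independently, with probability $t$. Let $\mu^t$ be the distribution of $(y,z,z^t)$. Define $\mu_k$ and $\mu_k^t$ in the same way with $S_k$ in place of $S$. For a finite set $F\subset G$, the relations $S_k$ and $S$ agree on $Fy$ with probability tending to one. Hence
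$$
\mu_k\to\mu\qquad\text{and}\qquad\mu^t_k\to\mu^t\qquad\text{weakly.}
$$
Furthermore $\mu_k$ and $\mu_k^t$ are factors of the product of $\Yb$ with the Bernoulli shift $[0,1]^G$, by maps that keep the coordinate $y$. Indeed the classes of $S_k$ are finite, so we can select a representative of each in a Borel way, and read the random data of a class from the coordinate $h$ for which $hy$ is its representative.

\begin{lem}\label{Xprops}
The system $\Xb$ is free and mixing and has a nontrivial Bernoulli factor. For every sofic approximation $\Sigma$ we have $h_\Sigma(\Xb)\ge h_\Sigma(\Yb)$.
\end{lem}

\begin{proof}
Freeness and the Bernoulli factor come from $\Yb$. Let $f,f'$ be functions of the coordinates of $(y,z)$ in a finite set $F$. By Proposition \ref{rel}(a), the probability that some class meets both $Fy$ and $Fgy$ tends to zero as $g\to\infty$. When no class does, $f$ and $f'\circ g$ are conditionally independent given $y$. Thus
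$$
\int f\cdot(f'\circ g)\,d\mu=\int\E(f\mid y)\cdot\big(\E(f'\mid y)\circ g\big)\,d\nu+o(1),
$$
and $\Xb$ is mixing because $\Yb$ is.

Let $\Ocal$ be an open neighborhood of $\mu$ and fix $k$ with $\mu_k\in\Ocal$. Approximate the factor map just described by one that reads finitely many coordinates of $y$ and finitely many binary digits. We obtain a finite set $B$, with uniform product measure $\beta$ on $B^G$, and a sliding block code $\pi:(y,b)\mapsto(y,z)$ such that $\pi_*(\nu\times\beta)\in\Ocal$. Given $x\in(\F^m)^{V_n}$, choose $b\in B^{V_n}$ uniformly and apply the local rule of $\pi$ at every point of $V_n$, obtaining a pair $(x,z)$. The frequency of any fixed pattern in $(x,z)$ has variance $O(1/|V_n|)$, and its mean differs by $o(1)$ from the probability of that pattern under $\pi_*(P_x\times\beta)$, uniformly in $x$. So there is a neighborhood $\Ocal'$ of $\nu$ such that, for large $n$, every $x$ with $P_x\in\Ocal'$ extends to a pair with $P_{(x,z)}\in\Ocal$. This proves the entropy inequality.
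\end{proof}

We write the points of $\Xb^\N$ as $\omega=(\omega_j)_j=(w,z)$, where $\omega_j=(w_j,z_j)$. The next lemma says that the labels are of no help in producing a point of $\Omega$. Its proof, in which a continuous path is unable to cross a gap, is a form of the overlap gap argument of Gamarnik and Sudan \cite{Ga-Su}.

\begin{lem}\label{nolabels}
Every measurable equivariant map $\Phi:X^\N\to\Omega$ is a.e.\ a function of $w$.
\end{lem}

\begin{proof}
The measure $(\mu_k^t)^\N$ is a factor of a countable product of systems with regular spectrum, so it is expanding. Hence so is the weak limit $(\mu^t)^\N$. Let $\phi(\omega)=\Phi(\omega)(e)$ and
$$
p(t)=(\mu^t)^\N\{\phi(w,z)\ne\phi(w,z^t)\}.
$$
By Lemma \ref{gap}, for each $t$ either $p(t)=0$ or $p(t)\ge\delta^2/2$.

Both $(w,z)$ and $(w,z^t)$ have distribution $\mu^\N$. So changing $\phi$ on a set of measure $\epsilon$ changes $p(t)$ by at most $2\epsilon$, for every $t$. For a function of finitely many coordinates the corresponding $p$ is a polynomial in $t$. It follows that $p$ is continuous. Since $p(0)=0$, we conclude that $p(1)=0$. But $z$ and $z^1$ are conditionally independent given $w$, so $\phi$ is a function of $w$.
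\end{proof}

We now come to the rigidity statement.

\begin{thm}\label{rigid}
For every factor map $\Psi:\Xb^\N\to\Xb$ there are $j\in\N$ and $\gamma\in Z(G)$ such that $\Psi(\omega)=\gamma\omega_j$ a.e.
\end{thm}

\begin{proof}
By Lemma \ref{nolabels} and equivariance we can write
$$
\Psi(\omega)=\big(\theta w,\ (u(h\omega))_{h\in G}\big),
$$
where $\theta\in\Theta$ and $u:X^\N\to\{0,1\}$. Put $\tau_k=\tau_k^\theta$. Under $\mu$ we have $\E(z(e)\mid y)=1/3$, and $z(c_k(y))=z(e)$ because $[c_k(y)y]=[y]$. Since $\Psi(\omega)$ has distribution $\mu$, it follows that
\begin{equation}\label{inv}
\E(u\mid\theta)=\tfrac13\qquad\text{and}\qquad u(c_k(\theta w)\,\omega)=u(\omega)\quad\text{a.e.}
\end{equation}

Given $w$, the labels are independent and are indexed by the countable set
$$
I(w)=\{(j,[gw_j]):j\in\N,\ g\in G\}.
$$
For $\iota\in I(w)$ let $\zeta_\iota$ be the label of $\iota$, normalized to have mean zero and variance one. The products $\zeta_J=\prod_{\iota\in J}\zeta_\iota$, over finite sets $J\subset I(w)$, form an orthonormal basis for the functions of the labels. Expand
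$$
u(w,\cdot)=\sum_J\hat u(w,J)\,\zeta_J .
$$
For every $g\in G$ we have $I(gw)=I(w)$, and the points $\omega$ and $g\omega$ give the same label to each index. So the second identity in (\ref{inv}) implies that for a.e.\ $w$
\begin{equation}\label{coef}
\hat u(\tau_kw,J)=\hat u(w,J)\qquad\text{for all $k$ and $J$.}
\end{equation}

\medskip

{\bf Part I}: the constant term.

The function $f(w)=\hat u(w,\emptyset)-\frac13$ satisfies $\E(f\mid\theta)=0$ by (\ref{inv}), and $f\circ\tau_k=f$ by (\ref{coef}). Proposition \ref{rel}(b) gives $f=0$. Thus for a.e.\ $w$ the $\{0,1\}$-valued function $u(w,\cdot)$ has mean $1/3$. In particular it is not constant.

\medskip

{\bf Part II}: only the class of $\theta w$ matters.

For $\iota\in I(w)$ put
$$
\rho(w,\iota)=\sum_{J\ni\iota}\frac{\hat u(w,J)^2}{|J|}.
$$
Then $\sum_\iota\rho(w,\iota)\le1$, and $\rho(\tau_kw,\iota)=\rho(w,\iota)$ by (\ref{coef}). Fix $j\in\N$, $g\in G$ and $\epsilon>0$, and let
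$$
A=\big\{w:\ \rho\big(w,(j,[gw_j])\big)\ge\epsilon\ \text{ and }\ [gw_j]\ne[\theta w]\big\}.
$$
For a finite set $F\subset G$, let $W_F$ be the set of $w$ such that every class $K\subset Gw_j$ with $\rho(w,(j,K))\ge\epsilon$ meets $Fw_j$. There are at most $1/\epsilon$ such classes, so $\bar\nu(W_F)\to1$ as $F$ increases to $G$. If $w\in A$ and $\tau_kw\in W_F$, then $[gw_j]=[h(\tau_kw)_j]$ for some $h\in F$. By Proposition \ref{rel}(c) the measure of the set of such $w$ tends to zero as $k\to\infty$. Since $\tau_k$ preserves $\bar\nu$, we get $\bar\nu(A)\le1-\bar\nu(W_F)$ for every $F$, and so $\bar\nu(A)=0$.

Consequently, for a.e.\ $w$, the function $u(w,\cdot)$ depends only on the labels of the indices $(j,[\theta w])$, where $j$ is such that $\theta w\in Gw_j$.

\medskip

{\bf Part III}: identifying $\Psi$.

By Parts I and II, for a.e.\ $w$ there is a $j$ with $\theta w\in Gw_j$. It is unique, since the points $w_j$ almost surely lie in different orbits. It is also a $G$-invariant function of $w$, and hence constant. By freeness $\theta w=\gamma(w)w_j$ for a unique $\gamma(w)\in G$, and equivariance gives
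$$
\gamma(gw)=g\gamma(w)g^{-1}.
$$
Let $\gamma$ be a value taken with positive probability. All its conjugates are taken with the same probability, so there are finitely many of them. The elements commuting with $\gamma$ therefore form an infinite subgroup, which leaves the set $\{w:\gamma(w)=\gamma\}$ invariant. Since $\Wb$ is mixing, this set has full measure. Then $\gamma$ has no other conjugates, that is, $\gamma\in Z(G)$.

Now $u(w,\cdot)$ is a $\{0,1\}$-valued function of the single label $z_j(\gamma)$, and its mean is $1/3$. The only such function is $z_j(\gamma)$ itself. So the equivariant maps $\Psi$ and $\omega\mapsto\gamma\omega_j$ agree at the coordinate $e$, and hence they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (2) is Theorem \ref{rigid}. If $E$ is an endomorphism of $\Xb$, then (2) applied to $\omega\mapsto E\omega_1$ gives $E\omega_1=\gamma\omega_j$. The coordinates are independent, so $j=1$, and this proves (1). The other assertions follow from Lemma \ref{Xprops} and Proposition \ref{base2}, in which $m$ can be taken arbitrarily large.
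\end{proof}

\begin{rmk}
Applying Theorem \ref{rigid} to each coordinate shows that every finite power $\Xb^n$ is coalescent, with centralizer $Z(G)^n\rtimes\Sym(n)$, and that $\Xb^{n+1}$ is not a factor of $\Xb^n$.

One may also replace $1/3$ by any $p\in(0,\frac12)$, obtaining a system $\Xb_p$ with all the same properties. The last paragraph of the proof of Theorem \ref{rigid} then shows that $\Xb_p$ is a factor of $\Xb_{p'}^\N$ only if $p=p'$. So there is a continuum of systems as in Theorem \ref{main}, none of them a factor of another.
\end{rmk}

Our entropy estimate holds for one specially constructed sofic approximation, and we have not shown that every nontrivial factor of $\Xb$ has positive entropy. For groups that are not sofic we obtain a Bernoulli factor but no entropy bound. This leaves the following questions.

\begin{prob}
Does every nonamenable sofic group have a free coalescent action of completely positive entropy? Does every nonamenable group that has a free ergodic action of positive Rokhlin entropy have a coalescent one?
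\end{prob}

\end{document}
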